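\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem (Separation of boundaries)}
\newtheorem*{thmA}{Theorem A (Completely invariant components)}
\newtheorem*{corB}{Corollary B (No Lakes of Wada, no hidden basins)}
\newtheorem*{corC}{Corollary C (Buried points)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\UU}{\mathcal U}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\title{A separation theorem for arbitrary entire functions,\\
and Baker's problem on completely invariant domains}
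\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be any transcendental entire function and let $V$ be a component of an attracting or parabolic basin of $f$. We prove that distinct prime ends of $V$ have disjoint impressions in the plane, and that the boundary of any other Fatou component meets $\partial V$ within a single impression. Nothing is assumed about singular values, growth or dynamic rays. We deduce that a transcendental entire function has at most one completely invariant Fatou component. Baker stated this in 1970, but his argument was later found to contain a gap which cannot be repaired. It also follows that attracting and parabolic components of transcendental entire functions are never Lakes of Wada, and that the analogue of Makienko's conjecture on buried points holds for every such function with an attracting or parabolic cycle.
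\end{abstract}

\section{Introduction}

Let $f:\C\to\C$ be a transcendental entire function. Its \emph{Fatou set} $F(f)$ is the largest open set on which the iterates $f^n$ form a normal family, and its \emph{Julia set} is $J(f)=\C\setminus F(f)$. The components of $F(f)$ are the \emph{Fatou components}. A periodic one is an immediate attracting or parabolic basin, a Siegel disk or a Baker domain (see \cite{Be}). By a \emph{basin component} we mean a Fatou component which is eventually mapped into an immediate attracting or parabolic basin. Basin components are simply connected. Closures and boundaries are taken in $\C$ throughout.

This paper is about how much boundary two Fatou components can share. For polynomials with connected Julia set, the Separation Theorem of Goldberg and Milnor \cite{GM} implies that two bounded periodic components lie on different sides of a pair of periodic rays landing together. Their closures therefore have at most one common point. Benini and Fagella \cite{BF} proved the same for finite compositions of entire functions of finite order with bounded singular set, provided that periodic rays land. That proviso holds when the postsingular set is bounded (see \cite{BR}).

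For a general entire function there is no system of rays to work with, and boundaries can be shared on a large scale. Mart\'i-Pete, Rempe and Waterman \cite{MRW} constructed infinitely many wandering domains with one common boundary, that is, \emph{Lakes of Wada}. This answers the transcendental version of a question of Fatou \cite{Fa}, but says nothing about periodic components.

Even the most extreme case has been unsettled. A Fatou component $U$ is \emph{completely invariant} if $f^{-1}(U)=U$, and then $\partial U=J(f)$. In 1970 Baker \cite{Ba70} stated that there can be at most one such component. Duval noticed a gap in the proof, and Rempe and Sixsmith \cite{RSi} showed that the underlying non-dynamical claim is false: for $e^z+z$ there are infinitely many disjoint simply connected domains with connected preimages. They recovered Baker's statement for functions with finitely many singular values, and under certain additional hypotheses, and left the general case open.

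We prove a separation theorem which holds for every transcendental entire function. Let $V$ be a basin component and $\phi:\D\to V$ a Riemann map. We identify the prime ends of $V$ with the points $\xi\in\partial\D$. The \emph{impression} of $\xi$ in the plane is
\[
I(\xi):=\{x\in\C :\ \phi(w_n)\to x \text{ for some sequence } w_n\to\xi\}.
\]
Every point of $\partial V$ belongs to some impression.

\begin{mainthm}
Let $f$ be a transcendental entire function and let $V$ be a basin component of $f$.
\begin{enumerate}
\item[(a)] If $\xi_1\ne\xi_2$ are prime ends of $V$, then $I(\xi_1)\cap I(\xi_2)=\emptyset$. Equivalently, $\phi^{-1}$ extends continuously to $\overline V$.
\item[(b)] If $U\neq V$ is any other Fatou component, then $\partial U\cap\partial V$ is contained in the impression of a single prime end of $V$.
\end{enumerate}
\end{mainthm}

The component $U$ may be periodic, preperiodic or wandering, and both components may be unbounded. For bounded basin components of polynomials much more is true: they are Jordan domains, by Roesch and Yin \cite{RY}. Unbounded ones are usually far from that, as the Cantor bouquets of the exponential family show. Their prime ends have been studied in \cite{BD99,Bar,Ki}, and under hypotheses on the singular orbits in \cite{JF}.

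The first consequence is the solution of Baker's problem.

\begin{thmA}
A transcendental entire function has at most one completely invariant Fatou component.
\end{thmA}

The second answers Fatou's question in the negative for basin components. Following \cite{BF}, call a bounded component of $\C\setminus\overline U$ a \emph{hidden component} of $U$.

\begin{corB}
Let $V$ be a basin component of a transcendental entire function, and let $U\ne V$ be a Fatou component. Then at most one point of $\partial U$ is accessible from $V$. In particular $\partial V\not\subset\partial U$. Hence $V$ does not have the same boundary as any other Fatou component, and it is not a hidden component of any of them.
\end{corB}

A point of $J(f)$ is \emph{buried} if it lies on the boundary of no Fatou component. Makienko's conjecture predicts that a rational map has buried points unless its second iterate has a completely invariant component. See \cite{CMMR}, and \cite{BD00} for the transcendental question.

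\begin{corC}
Let $f$ be a transcendental entire function with an attracting or parabolic cycle. Then exactly one of the following holds.
\begin{enumerate}
\item There is only one basin component. It is completely invariant, and there are no buried points.
\item The buried points form a dense $G_\delta$ subset of $J(f)$, and no Fatou component is completely invariant.
\end{enumerate}
\end{corC}

As in \cite{BF}, the basic tools are the index of non-closed arcs and the Argument Principle. Here they are applied to arcs inside Fatou components. Since $f$ has no poles, an arc which makes $m$ turns about a suitable point has an image which makes at least $2m-\mathrm{const}$ turns. On the other hand $f$ does not increase hyperbolic length, and an arc of bounded length can make only boundedly many turns. So Fatou components cannot spiral much. If the Main Theorem failed, there would be a Jordan curve made of at most two arcs in the Fatou set and at most two very short segments, and enclosing a definite part of $\partial V$. An iterate of this curve would spiral too much.

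A curve of this shape already appears in Baker's argument. What is new is the bound on the index, which uses the dynamics and so is not affected by the examples in \cite{RSi}. The role of rays is taken by unbounded connected sets of fast escaping points, provided by Rippon and Stallard \cite{RS12,RS19}. The method does not allow $V$ to be a Siegel disk, and it does not apply to maps with poles.

Section \ref{tools} contains the preliminary results. In Section \ref{turns} we prove the bound on the index, and in Section \ref{main} the Main Theorem. Theorem A and the corollaries are proved in Section \ref{cors}.

\section{Tools and preliminary results}\label{tools}

From now on $f$ is a transcendental entire function. We use the standard facts on boundary values of conformal maps from \cite[Chapters 1, 2 and 4]{Po}, and two classical theorems on inverse functions \cite[Chapter XI]{Ne}.
\begin{itemize}
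\item \emph{Gross's star theorem.} A holomorphic branch of $f^{-1}$ at a point $b$ continues analytically along almost every half-line starting at $b$.
\item \emph{Iversen's theorem.} If $G$ is a domain and $G'$ is a component of $f^{-1}(G)$, then $f(G')$ is dense in $G$.
\end{itemize}

\subsection{The index of an arc}

For a path $\gamma$ and a point $P\notin\gamma$, let $\ind(\gamma,P)$ be the total change of $\arg(z-P)$ along $\gamma$, divided by $2\pi$. This real number depends continuously on $P$, and is the winding number if $\gamma$ is closed. We shall use the following elementary facts.
\begin{enumerate}
\item[(I1)] If $\gamma$ lies in a convex set not containing $P$, then $|\ind(\gamma,P)|\le 1/2$.
\item[(I2)] For paths in a simply connected domain not containing $P$, the index depends only on the endpoints.
\item[(I3)] Let $C$ be closed, connected and unbounded, and let $e\in C$. Every closed curve in $\C\setminus C$ has index $0$ about $e$. Hence $\arg(z-e)$ has a continuous branch on $\C\setminus C$.
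\item[(I4)] (Argument Principle.) If $h$ is entire and has no zeros on the closed curve $\Gamma$, then $\ind(h\circ\Gamma,0)=\sum_{h(z)=0}\ind(\Gamma,z)$, where zeros are counted with multiplicity.
\end{enumerate}

\subsection{Unbounded sets which avoid the Fatou components}

Let $M(r)=\max_{|z|=r}|f(z)|$. For $R>0$ such that $M(r)>r$ for all $r\geq R$, consider the closed set of escaping points
\[
A_R(f):=\{z:\ |f^n(z)|\ge M^n(R)\ \text{ for all } n\ge0\}.
\]
It is called a \emph{spider's web} if it is connected and contains the boundaries of an increasing sequence of bounded simply connected domains which exhaust $\C$.

\begin{thm}[Rippon and Stallard]\label{RS}\ 
\begin{enumerate}
\item[(a)] {\rm\cite{RS19}} For some $R$ as above, either $A_R(f)$ is a spider's web, or it has uncountably many components, each of which is unbounded.
\item[(b)] {\rm\cite[Theorem 1.2]{RS12}} If a Fatou component $U$ meets $A_R(f)$, then every point of $\overline U$ escapes to infinity. If moreover $U$ is simply connected, then $\overline U\subset A_R(f)$.
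\item[(c)] {\rm\cite[Theorem 1.9]{RS12}} If $f$ has a multiply connected Fatou component, then $A_R(f)$ is a spider's web.
\end{enumerate}
\end{thm}

\begin{lem}[Barriers]\label{barriers}
Let $V$ be a basin component and let $U$ be a Fatou component, possibly equal to $V$, with $\partial U\cap\partial V\ne\emptyset$. Let $\UU$ be the family of Fatou components containing $f^n(U)$ or $f^n(V)$ for some $n\ge0$. Then all members of $\UU$ are simply connected. Moreover, there are infinitely many pairwise disjoint, closed, connected and unbounded sets which meet no member of $\UU$.
\end{lem}

\begin{proof}
Take $R$ as in Theorem \ref{RS}(a). Suppose first that $A_R(f)$ is not a spider's web. By (c) all Fatou components are simply connected. By (b) each of them meets at most one component of $A_R(f)$. There are only countably many Fatou components, so uncountably many components of $A_R(f)$ lie in $J(f)$. These are the required sets.

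Now suppose that $A_R(f)$ is a spider's web. The finitely many components in the orbit of $V$ contain no escaping points. Hence their closures lie in a bounded domain $G$ with $\partial G\subset A_R(f)$. A point of $\partial U\cap\partial V$ thus has its whole orbit in $G$. So every member of $\UU$ has a non-escaping boundary point in $G$. By (b) it does not meet $\partial G$, and therefore it is contained in $G$. The iterates are then bounded on each member, which is simply connected by the Maximum Principle. Disjoint half-lines outside $G$ are the required sets.
\end{proof}

\subsection{Boundary points of a basin}

In this subsection $V_0$ is an immediate attracting or parabolic basin with $f(V_0)\subset V_0$. The hyperbolic distance in $V_0$ satisfies
\begin{equation}\label{contract}
\dist_{V_0}(f^n(z),f^n(z'))\to0\qquad\text{for all } z,z'\in V_0.
\end{equation}
In the parabolic case this holds because all orbits enter a petal on which $f$ is conjugate to $z\mapsto z+1$ on a right half-plane.

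Let $V$ be a Fatou component with $f^n(V)\subset V_0$, and let $\phi:\D\to V$ and $\phi_n:\D\to V_0$ be Riemann maps. Put
\begin{equation}\label{inner}
g_n:=\phi_n^{-1}\circ f^n\circ\phi:\D\to\D .
\end{equation}
Suppose that $\phi$ has a finite radial limit $\phi(\zeta)$ at $\zeta\in\partial\D$, as it does almost everywhere. The image of the radius under $f^n\circ\phi$ is a curve in $V_0$ landing at the point $f^n(\phi(\zeta))\in\partial V_0$. Hence $g_n$ has a radial limit $\eta\in\partial\D$ at $\zeta$. By Lindel\"of's theorem, $\phi_n$ has the radial limit $f^n(\phi(\zeta))$ at $\eta$.

In particular $g_n$ is an inner function. An injective inner function is an automorphism of $\D$, so \eqref{contract} shows that $f$ is not injective on $V_0$.

\begin{lem}[Base points]\label{base}
There are uncountably many points $y\in\partial V_0$, accessible from $V_0$, with the following property. The point $y$ has two distinct preimages $y_1,y_2$, and there is a constant $c$ such that
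\begin{equation}\label{compare}
|\ind(\alpha,y_i)-\ind(\alpha,y)|\le c\qquad(i=1,2)
\end{equation}
for every path $\alpha$ in the Fatou set.
\end{lem}

\begin{proof}
The set $\partial V_0$ contains a non-degenerate continuum. Choose $b\in V_0$ which has two distinct non-critical preimages $b_1,b_2\in V_0$, and which is not collinear with some two points of this continuum. Then an interval of half-lines from $b$ meets $\partial V_0$. By Gross's theorem, along almost every one of them both branches of $f^{-1}$ taking $b$ to $b_1$ and $b_2$ can be continued. Let $y$ be the first point of $\partial V_0$ on such a half-line. This gives uncountably many choices of $y$.

The two lifts of $[b,y]$ are regular analytic arcs. They lie in $V_0$, except for their endpoints $y_1,y_2\in\partial V_0$. We have $y_1\ne y_2$, since otherwise the two branches would agree near $y$, and hence near $b$.

Fix $i$. If $y_i=y$ there is nothing to prove. Otherwise, the union of $[b,y]$, its lift starting at $b_i$, and a polygonal path from $b$ to $b_i$ in $V_0$ contains a crosscut $\kappa$ of $V_0$ joining $y$ to $y_i$. This crosscut consists of finitely many regular analytic arcs, so it is a finite union of graphs of functions over line segments. A graph has index at most $1$ in absolute value about any point outside it. Hence $z\mapsto2\pi\ind(\kappa,z)$ is a bounded branch of $\arg\frac{z-y_i}{z-y}$ on $\C\setminus\kappa$. This proves \eqref{compare} in all Fatou components other than $V_0$.

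On $V_0$ there is also a continuous branch of $\arg\frac{z-y_i}{z-y}$. It differs from the previous one by a constant on each of the two components of $V_0\setminus\kappa$. So it is bounded, and \eqref{compare} holds in $V_0$ too.
\end{proof}

\begin{lem}[Many preimages in every arc]\label{many}
Let $V$ be a Fatou component which is eventually mapped into $V_0$, with Riemann map $\phi$. Let $T\subset\partial\D$ be an open arc, $N\ge1$, and $Z\subset\C$ a countable set. Then there are $n\geq1$ with $f^n(V)\subset V_0$, a point $y'\in\partial V_0\setminus Z$ accessible from $V_0$, and $N$ points of $T$ at which $\phi$ has distinct finite radial limits, all mapped to $y'$ by $f^n$.
\end{lem}

\begin{proof}
For large $n$, normalize $\phi_n$ in \eqref{inner} so that $g_n(0)=0$. By \eqref{contract}, $g_n\to0$ locally uniformly.

Let $\mu_{n,\eta}$, for $\eta\in\partial\D$, be the Aleksandrov--Clark measures of $g_n$. Thus $\mu_{n,\eta}$ is the probability measure on $\partial\D$ whose Poisson integral is $\Re\frac{\eta+g_n}{\eta-g_n}$. Since $g_n$ is inner, $\mu_{n,\eta}$ is carried by the set where $g_n$ has radial limit $\eta$. The average of these measures over $\eta$ is normalized Lebesgue measure (see \cite[Chapter 9]{CMR}).

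As $n\to\infty$, the Poisson integrals tend to $1$ locally uniformly, and uniformly in $\eta$. So $\mu_{n,\eta}$ tends weakly to normalized Lebesgue measure, uniformly in $\eta$. Take $2N$ disjoint open subarcs of $T$, and fix $n$ so large that every $\mu_{n,\eta}$ gives positive mass to each of them.

Only countably many points are radial limits of $\phi$ at three or more points of $\partial\D$ (Moore's triod theorem). Each value is the radial limit only on a null set (the Riesz uniqueness theorem). Hence there is a Borel set $E\subset\partial\D$ of full measure on which $\phi$ has finite radial limits and takes each value at most twice.

For almost every $\eta$ we have $\mu_{n,\eta}(E)=1$, and $\phi_n$ has a finite radial limit $y'\notin Z$ at $\eta$. Fix such an $\eta$. Each of the $2N$ subarcs contains a point $\zeta\in E$ at which $g_n$ has radial limit $\eta$, so that $f^n(\phi(\zeta))=y'$. At least $N$ of the points $\phi(\zeta)$ are distinct.
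\end{proof}

\section{Fatou components cannot spiral}\label{turns}

Throughout this section we fix the following data.
\begin{itemize}
\item A family $\UU$ of simply connected Fatou components, such that $f$ maps each member into a member.
\item A point $y\in J(f)$ with two distinct preimages $y_1,y_2$ satisfying \eqref{compare}.
\item Three pairwise disjoint, closed, connected and unbounded sets $C_1,C_2,C_3$, which do not contain $y$ and meet no member of $\UU$.
\end{itemize}
Let $e_j$ be a point of $C_j$ closest to $y$, and let $\sigma_j$ be the open segment from $y$ to $e_j$. Then $\sigma_j\cap C_j=\emptyset$. For a path $\alpha$ avoiding $y$ and $e_j$, put
\[
\Theta_j(\alpha):=\ind(\alpha,y)-\ind(\alpha,e_j).
\]
This is the change along $\alpha$ of the multivalued function
\[
\theta_j(z):=\frac1{2\pi}\arg\frac{z-y}{e_j-z},
\]
which takes integer values exactly on $\sigma_j$.

\begin{prop}[Bounded index]\label{bounded}
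There is a constant $M$ such that $|\Theta_j(\alpha)|\le M$ for $j=1,2,3$ and for every path $\alpha$ in a member of $\UU$.
\end{prop}

The proof rests on a class of arcs for which all terms in the Argument Principle have the same sign.

\begin{defn}[Turns]
Let $m\geq1$ be an integer. An \emph{$m$-turn} of type $j$ is a simple arc in a member of $\UU$ along which a continuous branch of $\theta_j$ starts at $0$, ends at $m$, and lies strictly between these values otherwise.
\end{defn}

Both endpoints of an $m$-turn of type $j$ lie on $\sigma_j$. Any simple arc $\beta$ in a member of $\UU$ with $|\Theta_j(\beta)|\ge m+1$ contains an $m$-turn of type $j$, possibly after reversing the orientation.

\begin{lem}[Positivity]\label{positive}
Let $\alpha$ be an $m$-turn of type $j$. Let $\tau\subset\sigma_j$ be the segment from the end of $\alpha$ to its beginning, and let $\Gamma$ be the closed curve $\alpha$ followed by $\tau$. Then
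\[
\ind(\Gamma,y)=m\qquad\text{and}\qquad\ind(\Gamma,z)\ge0\ \text{ for all } z\notin\Gamma.
\]
In particular $\ind(\alpha,y)\ge m-\frac12$, and $\ind(\alpha,z)\ge-\frac12$ for all $z\notin\alpha$.
\end{lem}

\begin{proof}
The curve $\Gamma$ does not meet $C_j$, so $\ind(\Gamma,e_j)=0$ by (I3). Since $\theta_j$ is constant along $\tau$, we get $\ind(\Gamma,y)=\Theta_j(\alpha)=m$.

Consider the meromorphic function
\[
p(\zeta)=\frac{y+e_j\exp\zeta}{1+\exp\zeta},
\]
which is the inverse of $\log\frac{z-y}{e_j-z}$. The arc $\alpha$ lifts under $p$ to a crosscut $\widetilde\alpha$ of the strip $\{0<\Im\zeta<2\pi m\}$, running from the lower edge to the upper edge. For large $t$, let $Q$ be the Jordan domain in the strip which lies between the line $\{\Re\zeta=-t\}$ and $\widetilde\alpha$.

The image under $p$ of the positively oriented boundary of $Q$ consists of $\alpha$, two segments in $\sigma_j$ whose sum as a chain is $\tau$, and a small circle around $y$ traversed $m$ times. Let $z\notin\alpha\cup\sigma_j\cup\{y\}$, and take $t$ so large that $z$ is outside this circle. The Argument Principle for $p$ gives
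\[
\ind(\Gamma,z)=\nu(z)-\nu(\infty),
\]
where $\nu(w)$ is the number of preimages of $w$ under $p$ in $Q$. The function $p$ omits $e_j$, and $\ind(\Gamma,e_j)=0$. Taking $z=e_j$ therefore shows that $\nu(\infty)=0$. So $\ind(\Gamma,z)\ge0$, and by continuity this holds for all $z\notin\Gamma$. The last assertions follow from (I1) and continuity.
\end{proof}

\begin{lem}[Doubling]\label{double}
There is a constant $c_0\geq 0$ with the following property. For every $m$-turn $\alpha$, of any type, there is $l\in\{1,2,3\}$ such that
\[
\Theta_l(f\circ\alpha)\ge2m-c_0 .
\]
\end{lem}

\begin{proof}
The constants $c_1,c_2,c_3$ below do not depend on $\alpha$ or $m$. Let $B$ be a closed disk containing $y_1$, $y_2$ and the three segments $\sigma_j$. Write
\[
f-y=P\cdot h,
\]
where $P$ is a polynomial whose zeros are those of $f-y$ in $B$, and $h$ is entire with no zeros in $B$. All zeros of $f-y$ lie in $J(f)$, so none of them is on $\alpha$.

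Let $\tau$ and $\Gamma$ be as in Lemma \ref{positive}. By that lemma and (I4), we have $\ind(h\circ\Gamma,0)\ge0$. Since $\arg h$ has a bounded branch on $B\supset\tau$, it follows that $\ind(h\circ\alpha,0)\ge-c_1$.

The points $y_1$ and $y_2$ are zeros of $P$. By \eqref{compare} and Lemma \ref{positive}, we have $\ind(\alpha,y_i)\ge m-\frac12-c$. Each remaining zero of $P$ contributes at least $-\frac12$. Therefore
\begin{equation}\label{abouty}
\ind(f\circ\alpha,y)=\sum_{P(z)=0}\ind(\alpha,z)+\ind(h\circ\alpha,0)\ge2m-c_2 .
\end{equation}

The endpoints of $f\circ\alpha$ lie in the compact set $K:=f(B)$. As the $C_j$ are closed and disjoint, there is $\delta>0$ such that each point of $K$ is at distance less than $\delta$ from at most one of them. There are two endpoints and three sets. So for some $l$, both endpoints lie in the compact set
\[
K_l:=\{z\in K:\ \dist(z,C_l)\ge\delta\}.
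\]
The branch of $\arg(z-e_l)$ on $\C\setminus C_l$ given by (I3) is bounded on $K_l$. The path $f\circ\alpha$ lies in a member of $\UU$, and so avoids $C_l$. Hence $|\ind(f\circ\alpha,e_l)|\le c_3$. Together with \eqref{abouty}, this proves the lemma with $c_0=c_2+c_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Let $\ell(\alpha)$ denote the hyperbolic length of $\alpha$ in the member of $\UU$ containing it. On each member, the function $(z-y)/(e_j-z)$ is univalent and omits $0$ and $\infty$. By Koebe's $1/4$-theorem, its logarithmic derivative is bounded by twice the hyperbolic density. Thus every $m$-turn $\alpha$ satisfies
\begin{equation}\label{koebe}
m\le\ell(\alpha)/\pi .
\end{equation}

Fix an integer $m_0\ge c_0+2$, and suppose that $\alpha$ is an $m$-turn of finite length with $m\ge m_0$. Let $\beta$ be the hyperbolic geodesic joining the endpoints of $f\circ\alpha$, in the member of $\UU$ which contains them. By Schwarz's lemma, $\ell(\beta)\le\ell(\alpha)$. By (I2) and Lemma \ref{double}, for some $l$ we have
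\[
\Theta_l(\beta)=\Theta_l(f\circ\alpha)\ge2m-c_0\ge m+2 .
\]
So $\beta$ contains an $(m+1)$-turn, of length at most $\ell(\alpha)$. By induction there are $m'$-turns of length at most $\ell(\alpha)$ for all $m'\ge m$, which contradicts \eqref{koebe}.

Hence there is no $m_0$-turn of finite length. It follows that $|\Theta_j|<m_0+1$ on every geodesic arc in a member of $\UU$. By (I2) the same bound holds for all paths.
\end{proof}

\section{Proof of the Main Theorem}\label{main}

Replacing $f$ by an iterate does not change the Fatou components. So we may assume that $V$ is eventually mapped into an immediate attracting or parabolic basin $V_0$ with $f(V_0)\subset V_0$.

Suppose that (a) or (b) fails. Then there are prime ends $\xi_1\ne\xi_2$ of $V$ and points $x_1\in I(\xi_1)$, $x_2\in I(\xi_2)$ such that one of the following holds.
\begin{itemize}
\item We have $x_1=x_2$. In this case put $U:=V$.
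\item We have $x_1\ne x_2$, and both points lie on the boundary of a Fatou component $U\ne V$.
\end{itemize}
Normalize the Riemann map $\phi:\D\to V$ so that $\xi_1=-1$ and $\xi_2=1$. We shall construct a closed curve and estimate one of its indices in two incompatible ways.

\subsection*{Choice of the data}

Let $\UU$ be the family in Lemma \ref{barriers}; it contains $V_0$. By Lemma \ref{base}, there is a base point $y\in\partial V_0$ which is not on the forward orbit of $x_1$ or $x_2$. By Lemma \ref{barriers}, there are sets $C_1,C_2,C_3$ as required in Section \ref{turns}. Let $M$ be given by Proposition \ref{bounded}, and fix an integer
\[
N>2M+4 .
\]

Let $Z$ consist of $y$ and the forward orbits of $x_1$ and $x_2$. Apply Lemma \ref{many} to the open upper and lower half-circles $T^+$ and $T^-$. For each sign we obtain an iterate $n^\pm$, a point $y^\pm\in\partial V_0\setminus Z$, and $N$ points of $T^\pm$.

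Let $S^\pm\subset\overline\D$ be the union of the segments from $\pm i/2$ to these $N$ points. The map $\phi$ extends continuously to $S^\pm$, because its radial limits are also angular limits. Put
\[
X^\pm:=\phi(S^\pm),\qquad L:=\phi([-i/2,i/2]).
\]
The set $X^\pm$ is compact and connected. It lies in $V$, except for $N$ distinct points of $\partial V$ which $f^{n^\pm}$ maps to $y^\pm$. Since $y^\pm\notin Z$, neither $x_1$ nor $x_2$ belongs to $X^\pm$.

The points $y$ and $y^\pm$ are distinct and accessible from $V_0$. So there is a hyperbolic geodesic of $V_0$ landing at both. Let $\gamma^\pm$ be this geodesic together with its two endpoints. It does not contain $f^{n^\pm}(x_1)$ or $f^{n^\pm}(x_2)$, as these points are in $J(f)$ and differ from $y$ and $y^\pm$. Moreover, for each sign there is an index $j^\pm$ such that $C_{j^\pm}$ contains neither of these two points.

We can therefore choose closed disks $D_1,D_2$ centered at $x_1,x_2$, equal if $x_1=x_2$ and disjoint otherwise, which are so small that
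\begin{enumerate}
\item[(i)] $D_1\cup D_2$ does not meet $X^+\cup X^-\cup L$;
\item[(ii)] for each sign and for $k=1,2$, the set $f^{n^\pm}(D_k)$ lies in a disk which does not meet $\gamma^\pm\cup C_{j^\pm}$.
\end{enumerate}

\subsection*{Construction of the curve}

Since $x_k\in I(\xi_k)$, there are points $w_k\in\D$ arbitrarily close to $\xi_k$ with $\phi(w_k)\in D_k$. As $w_1\to-1$ and $w_2\to1$, the hyperbolic geodesic between them converges to $[-1,1]$. So we may assume that this geodesic misses $S^+\cup S^-$, and crosses $[-i/2,i/2]$ exactly once, transversally. Start at the crossing point, and follow the image of the geodesic under $\phi$ in both directions until it first meets $D_1\cup D_2$. Call the resulting arc $\beta\subset V$.

If both endpoints of $\beta$ are on the same disk, let $\Gamma$ be $\beta$ together with the chord joining them. Otherwise $x_1\ne x_2$, and both disks meet $U\neq V$. Then we take a simple arc $\alpha\subset U$ from $\partial D_1$ to $\partial D_2$ which meets the disks only at its endpoints. We let $\Gamma$ consist of $\beta$, $\alpha$ and the two chords joining their endpoints.

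In either case $\Gamma$ is a Jordan curve, made of at most two arcs in members of $\UU$ and at most two chords. It does not meet $X^+\cup X^-$. The arc $L$ joins $X^-$ to $X^+$ and crosses $\Gamma$ exactly once, transversally. Hence one of the sets $X^\pm$ lies in the bounded component of $\C\setminus\Gamma$. We fix this sign, and write $n$, $y'$, $\gamma$ and $j$ for $n^\pm$, $y^\pm$, $\gamma^\pm$ and $j^\pm$.

\subsection*{The final counting}

The curve $f^n\circ\Gamma$ avoids $y'$, by (ii) and because $y'\in J(f)$. There are at least $N$ preimages of $y'$ under $f^n$ inside $\Gamma$. So (I4) gives
\begin{equation}\label{lower}
|\ind(f^n\circ\Gamma,y')|\ge N .
\end{equation}

Let $\Gamma'$ be the closed curve obtained from $f^n\circ\Gamma$ as follows. We replace $f^n\circ\beta$, and $f^n\circ\alpha$ if it is present, by the hyperbolic geodesic with the same endpoints in the same Fatou component. By (I2), this does not change the index about $y'$.

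By (ii), the curve $\Gamma'$ does not meet $C_j$, so $\ind(\Gamma',e_j)=0$. Each of the geodesic arcs contributes at most $M$ to $|\Theta_j(\Gamma')|$, by Proposition \ref{bounded}. The image of each chord contributes at most $1$, by (ii) and (I1). Thus
\[
|\ind(\Gamma',y)|=|\Theta_j(\Gamma')|\le2M+2 .
\]

It remains to pass from $y$ to $y'$ along $\gamma$. By (ii), the images of the chords do not meet $\gamma$. Each of the geodesic arcs lies either in a Fatou component other than $V_0$, or in $V_0$ with its endpoints off $\gamma$. So it meets $\gamma$ at most once, and transversally. The indices of $\Gamma'$ about $y$ and $y'$ therefore differ by at most $2$, and
\[
|\ind(f^n\circ\Gamma,y')|=|\ind(\Gamma',y')|\le2M+4<N .
\]
This contradicts \eqref{lower}, and the Main Theorem is proved. \qed

\section{Proof of Theorem A and of Corollaries B and C}\label{cors}

\begin{proof}[Proof of Corollary B]
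Suppose that $\partial U\cap\partial V\neq\emptyset$. By part (b) of the Main Theorem, this set lies in one impression $I(\xi)$. A point $x\in\partial U$ which is accessible from $V$ is the radial limit of $\phi$ at some $\xi'$. Then $x\in I(\xi)\cap I(\xi')$, so $\xi'=\xi$ by part (a). There is thus at most one such point.

Infinitely many points of $\partial V$ are accessible from $V$, so $\partial V\not\subset\partial U$. Finally, a hidden component of $U$ has its boundary in $\partial U$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $U\ne V$ are completely invariant components. Then $\partial U=\partial V=J(f)$, so by Corollary B neither is a basin component. By Picard's theorem both are unbounded, and $f$ is injective on neither, so they are not Siegel disks. Hence $V$ is a Baker domain. Then infinity is accessible from $V$, and in this situation a direct argument in the spirit of \cite{Ba70,RSi} applies. We include it for completeness.

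Take $b\in V$ with two distinct non-critical preimages. The iterates tend to infinity locally uniformly in $V$, so the forward images of a path from $b$ to $f(b)$ form a curve in $V$ tending to infinity. Hence there is a simple polygonal curve $\gamma\subset V$ from $b$ to infinity, with finitely many vertices in each bounded set. By Gross's theorem we can move the vertices slightly, one after another, so that the two branches of $f^{-1}$ at $b$ continue along all of $\gamma$. The resulting lifts $\gamma_1,\gamma_2$ are disjoint simple curves which tend to infinity. They lie in $V$, by complete invariance.

Joining them by a compact arc in $V$, we obtain a simple curve $\Lambda\subset V$ which tends to infinity at both ends and contains tails of $\gamma_1$ and $\gamma_2$. There is a closed disk $B$, centered at $b$, with $f(\Lambda)\subset\gamma\cup B$. Let $H$ be the component of $\C\setminus\Lambda$ which does not contain $U$. It does not meet $J(f)=\partial U$, and it is bounded by $\Lambda\subset V$. So $H\subset V$.

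All points of sufficiently large modulus which are not on $\gamma$ belong to one component $G$ of $\C\setminus(\gamma\cup B)$. In particular $G$ meets $U$. Since $f$ is open and tends to infinity along $\gamma_1$, some point of $H$ near $\gamma_1$ is mapped into $G$. Let $G'$ be the component of $f^{-1}(G)$ containing this point. It does not meet $\Lambda$, so $G'\subset H$ and $f(G')\subset V$. But by Iversen's theorem $f(G')$ is dense in $G$, and so it meets $U$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary C]
If there is only one basin component, then it is the whole basin of the given cycle. So it is completely invariant, and its boundary is $J(f)$.

Suppose now that there are two basin components $V\ne V'$. We claim that $\partial U$ is nowhere dense in $J(f)$ for every Fatou component $U$. Otherwise there is an open set $O$ with $\emptyset\neq O\cap J(f)\subset\partial U$. Choose two points of $\partial V$ accessible from $V$, and two points of $\partial V'$ accessible from $V'$, none of which is the possible exceptional point of $f$. By the blowing-up property of the Julia set, for large $n$ all of them lie in $f^n(O)$. Hence they lie on the boundary of the Fatou component $U_n$ containing $f^n(U)$. Corollary B then gives both $U_n=V$ and $U_n=V'$, which is impossible. This proves the claim.

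By Baire's theorem, the buried points form a dense $G_\delta$ subset of $J(f)$. No Fatou component has boundary $J(f)$, so none is completely invariant.
\end{proof}

\end{document}
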